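\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\bf The Bose--Hubbard Gas in Casimir Boxes:\\ Absence of Mott Plateaus at Fractional Density}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We consider the ground states of the Bose--Hubbard model on $\ZZ^d$, for every $d\geq1$ and every strength of the on-site repulsion, including the hard core. We prove that the density, as a function of the chemical potential, can have a plateau only at an integer value. At every non-integer density the canonical chemical potential converges, the charge gap closes and the one-particle Green function is not integrable. The proof uses the fact, valid on any connected graph, that the ground-state energy is convex in the particle number and that its second difference is a lower bound for the spectral gap. We apply this in boxes whose long edge grows faster than the square root of the volume.

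\noindent{\bf AMS:} 82B10, 82B20, 81V70
\end{abstract}

\section{Introduction}

The accepted picture of lattice bosons with on-site repulsion at zero temperature goes back to Fisher, Weichman, Grinstein and Fisher \cite{FWGF}. In it the density is constant on certain intervals of the chemical potential (\textit{Mott plateaus}), and this happens at integer densities only. For strong repulsion the integer plateaus are known to exist, see \cite{FFU} and the references there. Much less is known about the claim that there are no others. The hard-core chain is a free Fermi gas and has none. For the hard-core gas in $d\geq2$, reflection positivity gives condensation at density $1/2$ \cite{KLS}, and it was shown in \cite{ALSSY} that there is no plateau at that density. Recent papers find the energy asymptotically at low density \cite{MNW} and at large coordination number \cite{FPP}, and the preprint \cite{OAI} proves condensation in the dilute continuum gas. To our knowledge, fractional plateaus on $\ZZ^d$ have not been excluded outside the two hard-core cases just mentioned.

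Theorems of \textit{Lieb--Schultz--Mattis} type \cite{LSM,OYA,Osh,Has,NS,BBDF} do not decide the question. At fractional density they produce low-lying states with the same particle number as the ground state. Such states may come from a density wave or from topological order, and both are compatible with a plateau. Indeed, a nearest-neighbour repulsion does create a plateau at density $1/2$ when the hopping is weak \cite{BKU,DFF}. A proof must therefore use the on-site form of the interaction.

Here we settle the question. \textit{In every dimension and for every on-site repulsion, plateaus occur at integer densities only} (Theorem \ref{main}). We also show that every plateau is a gapped phase with exponential decay of the Green function (Theorem \ref{gapped}), whereas at non-integer density this function obeys a power-law lower bound (Theorem \ref{critical}).

Our starting point is the study by Pul\'e and Zagrebnov \cite{PZ} of the canonical perfect Bose gas in anisotropic (\textit{Casimir}) boxes. They use the inequality $Z(N+1)Z(N-1)\leq Z(N)^2$ of \cite{LPZ} to obtain monotonicity in the particle number, and then enclose canonical quantities between grand-canonical ones. They also show that, as in the grand-canonical ensemble \cite{BL}, a long edge exceeding $\sqrt V$ changes the occupation of the low-lying states but not the thermodynamics. We take both ideas over to the interacting lattice gas. The zero-temperature form of their inequality, convexity of the energy in $N$, survives the interaction. Its proof also bounds the spectral gap from below and yields a correlation inequality. A plateau then forces a gap in wide boxes of every shape, and in a Casimir box such a gap requires an integer density.

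Several tools are adapted from elsewhere. The use of two copies of the system follows Ginibre \cite{Gin} and Lebowitz \cite{Leb}. The identification of quantum numbers by the Perron--Frobenius theorem follows Lieb and Mattis \cite{LM}; see \cite{KT} for spinor bosons. Lemma \ref{simon} is an inequality of Simon's type \cite{Sim}, obtained from a Ward identity as in \cite{AS}. Lemma \ref{stable} adapts an argument of \cite{BKR}. Lemma \ref{twist} is the twist of \cite{LSM}, with the tilted boundary conditions of \cite{YO}.

In Section 2 we derive the consequences of a plateau in the grand-canonical ensemble. Section 3 opens with inequalities for canonical ground states that hold at all densities. Its three subsections treat a plateau, the Casimir boxes and a non-integer density. Section 4 comments on the results and on what remains open. The rest of this section fixes the notation.

A \textit{box} is a quotient $\Lambda=\ZZ^d/\mathcal L$ by a sublattice of finite index $V$. Its \textit{width}, always at least $3$, is the smallest sup-norm of a non-zero vector of $\mathcal L$. We write $\Lambda\to\infty$ when the width tends to infinity. Periodic rectangular boxes of any shape are examples. Let $a_x^*,a_x$ be boson operators, $n_x=a_x^*a_x$ and $\cN=\sum_x n_x$. The Hamiltonian is
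\begin{equation}\label{H}
H=-\sum_{x\sim y}a_x^*a_y+\frac U2\sum_x n_x(n_x-1),\qquad 0<U\leq\infty,
\end{equation}
where the first sum is over ordered pairs of nearest neighbours. For $U=\infty$ we restrict to the subspace where all $n_x\leq1$, drop the second sum, and let $a_x$ denote the operator compressed to that subspace.

Let $E(N)$ and $E^*(N)$ be the lowest and the second lowest eigenvalue of $H$ with $N$ particles. By the Perron--Frobenius theorem the normalized ground state $\Psi_N$ is unique. We choose it strictly positive in the occupation number basis, and it is then translation invariant. For $N\geq1$ (and $N\leq V-1$ if $U=\infty$) and a chemical potential $\mu$ we put
\begin{equation}\label{omega}
\omega_+=E(N+1)-E(N)-\mu,\qquad \omega_-=\mu-E(N)+E(N-1).
\end{equation}
The \textit{charge gap} is $\Delta(N)=\omega_++\omega_-=E(N+1)+E(N-1)-2E(N)$.

Let $K=H-E(N)-\mu(\cN-N)$, so that $K\Psi_N=0$, and let $\la\,\cdot\,\ra$ be the expectation in $\Psi_N$. For $\tau_1>\dots>\tau_k$ we define
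\begin{equation}
\la A_1(\tau_1)\cdots A_k(\tau_k)\ra
=\la A_1e^{-(\tau_1-\tau_2)K}A_2\cdots e^{-(\tau_{k-1}-\tau_k)K}A_k\ra .
\end{equation}
Factors written in another order are always understood to be rearranged by decreasing time. For $\xi=(x,\tau)$ we write $a(\xi)=a_x(\tau)$ and $\|\xi\|=\max(|x|,|\tau|)$, where $|x|$ is the sup-norm distance from $0$ in $\Lambda$. The \textit{Green function} and the \textit{truncated susceptibility} are
\begin{equation}\label{G}
G(\xi)=\la a(\xi)\,a^*(0)\ra,\qquad
\chi_R=\int_{-R}^{R}\sum_{|x|\leq R}G(x,\tau)\,d\tau ,\quad R=1,2,\dots
\end{equation}
The function $G$ is non-negative and extends continuously to all $\xi\neq0$.

In the grand-canonical ensemble let
\begin{equation}
g_\Lambda(\mu)=\frac1V\min_N\{E(N)-\mu N\}.
\end{equation}
If $N$ attains this minimum we call $\Psi_N$ a \textit{$\mu$-ground state}. In that case $K\geq0$ and $\omega_\pm\geq0$.

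\medskip\noindent{\bf Remark 1.1}\ \ For $U=\infty$ the model is the spin-$1/2$ $XY$ model in a magnetic field $\mu$ along the conserved axis. Our result says that its magnetization curve has no plateau between the two saturated values.

\medskip\noindent{\bf Remark 1.2}\ \ Constants may depend on $d$, $U$ and $\mu$, but never on $\Lambda$. All the vectors we use have a bounded number of particles, so no domain questions arise.

\section{Plateaus of the Bose--Hubbard Gas in the Grand-Canonical Ensemble}

The first statement is standard. We give the proof because we need it for boxes of unusual shape.

\begin{proposition}\label{limit}
The limit $g(\mu)=\lim_{\Lambda\to\infty}g_\Lambda(\mu)$ exists, is concave and does not depend on the shape of the boxes. For $\mu$-ground states, $N/V$ is bounded and its limit points lie in $[\rho_-(\mu),\rho_+(\mu)]$, where $\rho_\pm(\mu)=-g'(\mu\pm0)$.
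\end{proposition}

\begin{proof}
We have $\pm(a_x^*a_y+a_y^*a_x)\leq n_x+n_y$, and the lowest eigenvalue of $H-\mu\cN$ is at most $0$. Hence $\sum_x\la n_x^2\ra\leq CV$ in its ground states, and this remains true if any set of bonds is deleted. By the Schwarz inequality, deleting $\varepsilon V$ bonds changes $g_\Lambda$ by at most $C\sqrt\varepsilon$.

If $\Lambda$ has width $\ell$, the Voronoi cell of $\mathcal L$ is convex and contains a ball of radius $\ell/2$. The cubes of side $k$ of a fixed grid which lie inside it therefore cover all but a fraction $O(k/\ell)$ of the sites. Deleting the bonds that lie in none of these cubes, we find that $g_\Lambda$ is within $C(1/k+k/\ell)^{1/2}$ of the corresponding quantity for one isolated cube. This proves convergence. The last assertion holds because $-N/V$ is a supergradient of the concave function $g_\Lambda$ at $\mu$.
\end{proof}

We call $\rho>0$ \textit{admissible} if $U<\infty$, or if $U=\infty$ and $\rho<1$. The densities $\rho_\pm(\mu)$ vanish for $\mu<-2d$. As $\mu\to\infty$ they tend to $\infty$, or to $1$ if $U=\infty$. So for admissible $\rho$ the set
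\[
I(\rho)=\{\mu:\rho_-(\mu)\leq\rho\leq\rho_+(\mu)\}
\]
is a non-empty compact interval. It is the subdifferential at $\rho$ of the energy density $e(\rho)=\sup_\mu\{g(\mu)+\mu\rho\}$. We say that $I(\rho)$ is a \textit{plateau} if it has more than one point, that is, if $e$ has a cusp at $\rho$. On a plateau $g$ is affine with slope $-\rho$.

A plateau is a statement about energies per unit volume. The two lemmas below turn it into information on single particles. A \textit{word} of length $L$ is a product of $L$ factors of the form $a_x$ or $a_x^*$.

\begin{lemma}\label{words}
If $\Psi$ is a $\mu$-ground state and $w$ is a word of length $L\geq1$, then $\|w\Psi\|\leq(CL)^{L/2}$.
\end{lemma}

\begin{proof}
For $U=\infty$ this is trivial. For $U<\infty$ let $M_k=\la a_x^{*k}a_x^k\ra$. Since $K\geq0$, we have $\la a_x^{*k}[K,a_x^k]\ra\geq0$. For $k\geq1$ this reads
\[
UM_{k+1}+\Big(\frac{U(k-1)}2-\mu\Big)M_k\leq\sum_{y\sim x}\la a_x^{*k}a_x^{k-1}a_y\ra .
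\]
Let $f(n)=n(n-1)\cdots(n-k+2)$, which is non-decreasing on the non-negative integers. Then $f(n_x)n_y\leq f(n_x)n_x+f(n_y)n_y$, so
\[
\|a_x^{k-1}a_y\Psi\|^2=\la f(n_x)n_y\ra\leq2\{M_k+(k-1)M_{k-1}\}.
\]
The Schwarz inequality now gives $M_{k+1}\leq C(M_k+kM_{k-1})$. As $M_0=1$ and $M_1=N/V\leq C$, induction gives $M_k\leq C^k\sqrt{k!}$. Thus $\la e^{n_x}\ra=\sum_k(e-1)^kM_k/k!\leq C$.

If the factors of $w$ sit at $x_1,\dots,x_L$, then $w^*w\leq\prod_i(n_{x_i}+L)$. By H\"older's inequality and translation invariance,
\[
\|w\Psi\|^2\leq\la(n_0+L)^L\ra\leq L!\,e^L\la e^{n_0}\ra .\qedhere
\]
\end{proof}

\begin{lemma}\label{stable}
Suppose that $[\mu-\delta,\mu+\delta]$, $\delta>0$, lies in a plateau. Let $A$ be a fixed polynomial in the $a_x,a_x^*$, $x\in\ZZ^d$, which either adds one particle or removes one. Then in $\mu$-ground states
\begin{equation}\label{stab}
\liminf_{\Lambda\to\infty}\la A^*(K-\delta)A\ra\geq0 .
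\end{equation}
\end{lemma}

\begin{proof}
Put $K'=K\mp\delta(\cN-N)$, with the upper sign if $A$ adds a particle. Then $K'\Psi_N=0$, and the expectation in (\ref{stab}) equals $\la A^*K'A\ra=\la A^*[K',A]\ra$. By Proposition \ref{limit},
\begin{equation}\label{almost}
\inf\operatorname{spec}K'=V\{g_\Lambda(\mu\pm\delta)-g_\Lambda(\mu)\}\pm\delta N=o(V).
\end{equation}

Let $B$ be the support of $A$ and $\cN_B=\sum_{x\in B}n_x$. Let $\Pi$ be the projection onto $\cN_B\leq M$ and put $A_M=A\Pi$. The commutator of $K'$ with an operator supported in $B$ involves only the terms of $K'$ that meet $B$. For words $w,w'$ we have
\[
\|w(1-\Pi)w'\Psi_N\|\leq M^{-1}\|w\cN_Bw'\Psi_N\| .
\]
By Lemma \ref{words}, $\la A_M^*[K',A_M]\ra$ therefore tends to $\la A^*[K',A]\ra$ as $M\to\infty$, uniformly in $\Lambda$. It is enough to prove the lemma for $A_M$.

Fix $M$. For small $\varepsilon>0$ put $L_1=\sqrt\varepsilon A_M$ and $L_0=(1-\varepsilon A_M^*A_M)^{1/2}$. The map $\varrho\mapsto L_0\varrho L_0^*+L_1\varrho L_1^*$ takes states to states and acts only in $B$. The operator $Y=L_0-1$ satisfies $Y=\Pi Y\Pi$ and $\|Y\|=O(\varepsilon)$. Applied to $\Psi_N$, the map changes the expectation of $K'$ from $0$ to
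\begin{equation}\label{change}
\varepsilon\la A_M^*K'A_M\ra+\la Y[K',Y]\ra=\varepsilon\la A_M^*K'A_M\ra+O(\varepsilon^2),
\end{equation}
with an error that is uniform in $\Lambda$.

Now choose a maximal family of translates of $B$ at mutual distance at least $2$, and apply the translated map in each. The family has at least $cV$ members, with $c>0$ depending only on $B$. No term of $K'$ meets two of them, so the changes in energy add, and each of them equals (\ref{change}). By (\ref{almost}) the lower limit of (\ref{change}) as $\Lambda\to\infty$ is non-negative. Divide by $\varepsilon$ and let $\varepsilon\downarrow0$.
\end{proof}

\begin{proposition}\label{bounded}
If $\mu$ is an interior point of a plateau, there is a constant $C_0$, independent of $R$, such that in $\mu$-ground states $\limsup_{\Lambda\to\infty}\chi_R\leq C_0$ for every $R$.
\end{proposition}

\begin{proof}
Choose $\delta$ as in Lemma \ref{stable}. Let $B=\{x:|x|\leq R\}$, $A_+=\sum_{x\in B}a_x^*$ and $A_-=A_+^*$. Let $\sigma_\Lambda^\pm$ be the spectral measure of $K$ in the vector $A_\pm\Psi_N$. It is carried by $[0,\infty)$.

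We first bound its moments. Write $D=[K,\,\cdot\,]$. Both $Da_x$ and $Da_x^*$ are combinations of words of length at most $3$, supported on $x$ and its neighbours. This holds also for $U=\infty$, where $[a_x,a_x^*]=1-2a_x^*a_x$. By the Leibniz rule, $D^kA_\pm$ is a combination of words of length at most $2k+1$, and the moduli of its coefficients sum to at most $|B|C^k\,1\cdot3\cdots(2k-1)$. Since $K^kA_\pm\Psi_N=(D^kA_\pm)\Psi_N$, Lemma \ref{words} gives
\[
\int\omega^k\,\sigma_\Lambda^\pm(d\omega)\leq|B|^2(Ck)^{2k},\qquad k\geq1 .
\]
Hence $\int e^{c\sqrt\omega}\,\sigma^\pm_\Lambda(d\omega)$ is bounded uniformly in $\Lambda$ for some $c>0$.

Take a sequence of boxes along which $\chi_R$ tends to its upper limit. Passing to a subsequence, the $\sigma_\Lambda^\pm$ converge weakly, together with all their moments, to measures $\sigma^\pm$. For a real polynomial $q$ we apply Lemma \ref{stable} to $A=q(D)A_\pm$ and obtain
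\[
\int(\omega-\delta)\,q(\omega)^2\,\sigma^\pm(d\omega)\geq0 .
\]
Polynomials are dense in $L^2((1+\omega)\sigma^\pm)$. Indeed, the even measure obtained from $(1+\omega)\sigma^\pm$ by the substitution $\omega=s^2$ has an exponential moment. So polynomials in $s$ are dense in its $L^2$ space, and even polynomials are dense among the even functions. Letting $q$ tend to the indicator function of $[0,\delta)$, we conclude that $\sigma^\pm([0,\delta))=0$.

Each point of $B$ can be written as $x-y$, with $x,y\in B$, in at least $2^{-d}|B|$ ways. Since $G\geq0$,
\[
\chi_R\leq\frac{2^d}{|B|}\sum_\pm\int\!\!\int_0^Re^{-\tau\omega}\,d\tau\,\sigma_\Lambda^\pm(d\omega).
\]
For $\omega\geq\delta$ the inner integral is at most $\omega/\delta^2$. Finally,
\[
\sum_\pm\int\omega\,\sigma_\Lambda^\pm(d\omega)=\la[A_-,[K,A_+]]\ra\leq C|B|,
\]
because $[a_y,[K,a_x^*]]$ vanishes for $|x-y|>1$ and otherwise has bounded expectation. Thus we may take $C_0=2^dC/\delta^2$.
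\end{proof}

\section{Convexity, Gaps and Correlations of the Bose--Hubbard Gas in the Canonical Ensemble}

We begin with results that hold for every particle number. The first two need no translation invariance, and we prove them for
\begin{equation}\label{Hgen}
H=-\sum_{x\neq y}t_{xy}a_x^*a_y+\sum_xv_xn_x+\frac U2\sum_xn_x(n_x-1)
\end{equation}
on any finite set of $V\geq2$ sites. Here the $v_x$ are real, $t_{xy}=t_{yx}\geq0$, and the bonds with $t_{xy}>0$ form a connected graph.

\begin{theorem}\label{convex}
For $0<U<\infty$ and $N\geq1$,
\begin{equation}\label{gaps}
0<E(N+1)+E(N-1)-2E(N)<E^*(N)-E(N).
\end{equation}
For $U=\infty$ and $1\leq N\leq V-1$ the same holds with non-strict inequalities.
\end{theorem}

\begin{proof}
Let $U<\infty$. Take a second copy of the system, with operators $a_x'$, and let $\mathbb H=H\otimes1+1\otimes H$. The operators
\begin{equation}\label{bc}
b_x=\frac{a_x+a_x'}{\sqrt2},\qquad c_x=\frac{i(a_x-a_x')}{\sqrt2}
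\end{equation}
describe two independent species of bosons with the same vacuum $\Omega$. Put $m_x=n_x+n_x'=b_x^*b_x+c_x^*c_x$. We have $b_x^2+c_x^2=2a_xa_x'$ and
\[
n_x(n_x-1)+n_x'(n_x'-1)=m_x(m_x-1)-2(a_xa_x')^*(a_xa_x').
\]
Therefore
\begin{eqnarray}
\mathbb H&=&-\sum_{x\neq y}t_{xy}(b_x^*b_y+c_x^*c_y)+\sum_x\Big\{v_xm_x+\frac U2m_x(m_x-1)\Big\}\nonumber\\
&&-\frac U4\sum_x(b_x^{*2}+c_x^{*2})(b_x^2+c_x^2).\label{double}
\end{eqnarray}
In the occupation number basis of $b$ and $c$, all off-diagonal elements of $\mathbb H$ are non-positive. Positivity of vectors in the doubled system will refer to this basis.

The exchange of the two copies fixes $b_x$ and changes the sign of $c_x$. It is thus the parity of the number of $c$-particles. Let $\mathcal H_+$ and $\mathcal H_-$ be the spaces of symmetric and of antisymmetric vectors with $2N$ particles in all. The matrix of $\mathbb H$ is irreducible on each. Indeed, the hopping terms can bring all the particles to one site, and there the last sum in (\ref{double}) changes the number of $c$-particles by $\pm2$. Hence $\mathbb H$ has a unique ground state $\Phi_\pm$ in $\mathcal H_\pm$, and it is strictly positive.

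The operator $J=(\cN-\cN')^2$ commutes with $\mathbb H$ and preserves $\mathcal H_\pm$, so $\Phi_+$ and $\Phi_-$ are eigenvectors of $J$. Fix a site and omit its label. The vectors
\begin{eqnarray*}
(b^{*2}+c^{*2})^N\Omega&=&(2a^*a'^*)^N\Omega\ \in\mathcal H_+,\\
b^*c^*(b^{*2}+c^{*2})^{N-1}\Omega&=&-\tfrac i2(a^{*2}-a'^{*2})(2a^*a'^*)^{N-1}\Omega\ \in\mathcal H_-
\end{eqnarray*}
are non-zero and non-negative, and they have $J=0$ and $J=4$ respectively. They are not orthogonal to $\Phi_+$ and $\Phi_-$. Thus $J\Phi_+=0$ and $J\Phi_-=4\Phi_-$.

It follows that $\Phi_+$ has $N$ particles in each copy. Hence, up to a phase,
\begin{equation}\label{positive}
\Psi_N\otimes\Psi_N=\Phi_+ .
\end{equation}
The symmetrization of $\Psi_{N+1}\otimes\Psi_{N-1}$ is another eigenvector in $\mathcal H_+$, so its energy exceeds $2E(N)$. This is the first inequality.

The vector $\Phi_-$ has $N+1$ particles in one copy and $N-1$ in the other, so its energy is at least $E(N+1)+E(N-1)$. Let $\Psi$ be an $N$-particle eigenvector with energy $E^*(N)$. The antisymmetrization of $\Psi_N\otimes\Psi$ is an eigenvector in $\mathcal H_-$ with $J=0$, and is therefore orthogonal to $\Phi_-$. Hence $E(N)+E^*(N)>E(N+1)+E(N-1)$, which is the second inequality.

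Each sector is finite-dimensional. As $U\to\infty$, the eigenvalues in (\ref{gaps}) converge to those of the hard-core gas.
\end{proof}

\noindent{\bf Remark:}\ \ The second inequality is sharp: it is an equality for the hard-core gas on an open chain. For $U=\infty$ convexity is related to the real-rootedness results of \cite{HL,BBL}, and we claim no priority for that special case.

\medskip
The next theorem bounds the truncated four-point function by the exchange term of Wick's rule.

\begin{theorem}\label{wick}
Let $0<U\leq\infty$ and $\mu\in\mathbb R$, and let $N$ be as in Theorem \ref{convex}. For points $\xi_1,\dots,\xi_4$ with distinct times put $G_{ij}=\la a(\xi_i)a^*(\xi_j)\ra$ and $W=\la a(\xi_1)a^*(\xi_2)a(\xi_3)a^*(\xi_4)\ra$. Then
\begin{equation}\label{four}
|W-G_{12}G_{34}|\leq G_{14}G_{32}.
\end{equation}
\end{theorem}

\begin{proof}
Let $U<\infty$. In the basis used above, the operators $b_x$, $c_x$, their adjoints and $e^{-\tau K}\otimes e^{-\tau K}$, $\tau>0$, have non-negative matrix elements. By (\ref{positive}), every time-ordered product of the $b$'s, the $c$'s and their adjoints has a non-negative expectation in $\Psi_N\otimes\Psi_N$. Insert (\ref{bc}) and keep the terms that conserve the particle number in each copy. This gives
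\begin{eqnarray*}
0\ \leq\ 2\la b(\xi_1)c^*(\xi_2)c(\xi_3)b^*(\xi_4)\ra&=&W-G_{12}G_{34}+G_{14}G_{32},\\
0\ \leq\ 2\la b(\xi_1)c^*(\xi_2)b(\xi_3)c^*(\xi_4)\ra&=&-W+G_{12}G_{34}+G_{14}G_{32},
\end{eqnarray*}
which is (\ref{four}).

As $U\to\infty$, $\Psi_N$ tends to the hard-core ground state. For $\tau>0$, $e^{-\tau K}$ tends in each sector to the hard-core semigroup multiplied by the projection onto the hard-core subspace. Since the times are distinct, $W$ and the $G_{ij}$ converge to their hard-core values.
\end{proof}

We now return to (\ref{H}) and combine Theorem \ref{wick} with conservation of the particle number. In the next lemma $\mu$ is arbitrary and $\Psi_N$ need not be a $\mu$-ground state.

\begin{lemma}\label{simon}
Let the width of $\Lambda$ exceed $2R$ and put $\theta_R=(1+4d)\chi_R/R$. Then
\begin{equation}\label{iterate}
G(\xi)\leq\theta_R\max_{\|\eta\|\leq R}G(\xi-\eta)\qquad\mbox{whenever }\|\xi\|>R,
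\end{equation}
and
\begin{equation}\label{key}
\theta_R\geq e^{-R|\omega_+|},\qquad\theta_R\geq e^{-R|\omega_-|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=(x,\tau)$ with $\|\xi\|>R$. By continuity we may assume that $\tau\neq0$. Fix $r\in\{0,\dots,R-1\}$ and $T\in(0,R]$ with $T\neq|\tau|$. Let $B=\{u:|u-x|\leq r\}$ and $Q=\sum_{u\in B}n_u$. For $|s-\tau|\leq T$ define
\[
F(s)=\la a(\xi)a^*(0)Q(s)\ra-G(\xi)\la Q\ra .
\]
Since $[Q,a_x]=-a_x$, the function $F$ jumps by $-G(\xi)$ at $s=\tau$. It has no other jump, because either $|\tau|>T$, or $|x|>r$ and $Q$ commutes with $a_0^*$. Elsewhere $F'(s)=\la a(\xi)a^*(0)[K,Q](s)\ra$, where
\[
[K,Q]=\sum_{u\in B,\ v\notin B,\ u\sim v}(a_u^*a_v-a_v^*a_u),\qquad\la[K,Q]\ra=0 .
\]
We obtain the Ward identity
\begin{equation}\label{ward}
G(\xi)=F(\tau-T)-F(\tau+T)+\int_{\tau-T}^{\tau+T}F'(s)\,ds .
\end{equation}

In (\ref{four}) take $\xi_1=\xi$, $\xi_2=0$, $\xi_3=(v,s)$ and $\xi_4=(u,s')$, and let $s'\downarrow s$. For $s\neq0,\tau$ and any sites $u,v$ this gives
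\[
\big|\la a(\xi)a^*(0)(a_u^*a_v)(s)\ra-G(\xi)\la a_u^*a_v\ra\big|\leq G(x-u,\tau-s)\,G(v,s).
\]
We apply this bound to each term of (\ref{ward}). In each case $(v,s)=\xi-\eta$ with $\|\eta\|\leq R$. Hence (\ref{iterate}) holds with $\theta_R$ replaced by
\[
\sum_{|y|\leq r}\{G(y,T)+G(y,-T)\}+2d\int_{-T}^{T}\sum_{|y|\in\{r,r+1\}}G(y,s)\,ds .
\]
The average of this expression over $r$ and $T$ is at most $\chi_R/R+4d\chi_R/R$. This proves (\ref{iterate}).

The number $f=(\Psi_{N+1},a_x^*\Psi_N)$ is strictly positive and independent of $x$, and $e^{\omega_+\tau}G(x,\tau)\to f^2$ as $\tau\to+\infty$. Multiplying (\ref{iterate}) by $e^{\omega_+\tau}$ and taking this limit, we get $f^2\leq\theta_Re^{R|\omega_+|}f^2$. The bound with $\omega_-$ follows in the same way from $\tau\to-\infty$.
\end{proof}

\subsection{Case of a plateau.}

By its definition, a plateau would allow $o(V)$ particles to be added at no cost in energy. We show that this does not happen in a wide box, whatever its shape.

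\begin{theorem}\label{gapped}
Let $\mu$ be an interior point of a plateau. There are $c,C>0$ such that in every sufficiently wide box each $\mu$-ground state satisfies
\begin{equation}
\omega_\pm\geq c,\qquad E^*(N)-E(N)\geq2c,\qquad G(\xi)\leq Ce^{-c\|\xi\|}.
\end{equation}
\end{theorem}

\begin{proof}
The ratio $N/V$ tends to the density of the plateau, which is admissible, so Theorem \ref{convex} and Lemma \ref{simon} apply in wide boxes. With $C_0$ as in Proposition \ref{bounded}, fix $R\geq2(1+4d)(C_0+1)$. Then $\theta_R\leq1/2$ in all sufficiently wide boxes.

Since $\omega_\pm\geq0$, (\ref{key}) gives $\omega_\pm\geq c:=R^{-1}\ln2$. Theorem \ref{convex} then gives $E^*(N)-E(N)\geq\omega_++\omega_-\geq2c$. Finally $G\leq1+N/V$, by the Schwarz inequality and $K\geq0$. Iterating (\ref{iterate}) we obtain $G(\xi)\leq(1+N/V)\,2^{1-\|\xi\|/R}$.
\end{proof}

\subsection{Case of Casimir boxes with $\alpha_1>1/2$.}

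For an integer $\ell\geq3$ let $V=\ell^{2d}$. Let $\Lambda_\ell$ be the quotient of $\ZZ^d$ by the kernel of the homomorphism
\[
x\mapsto x_1+\ell x_2+\dots+\ell^{d-1}x_d\pmod V .
\]
If $|x_j|<\ell$ for all $j$, this sum is smaller than $V$ in modulus and vanishes only for $x=0$. So $\Lambda_\ell$ has width at least $\ell$. It is a box with $d-1$ edges of length $\ell$ and one of length $V^{\alpha_1}$, where $\alpha_1=(d+1)/2d>1/2$, whose faces are glued with a shift. We identify it with the cyclic group $\ZZ_V$, in which $z\sim z\pm\ell^j$ for $0\leq j<d$.

\begin{lemma}\label{twist}
In $\Lambda_\ell$, if $N/V$ is not an integer, then
\begin{equation}
E^*(N)-E(N)\leq\frac{4\pi^2d}{\ell^2}\,\frac NV .
\end{equation}
\end{lemma}

\begin{proof}
Let $X=\exp(2\pi i\sum_zzn_z/V)$. The translation $z\mapsto z+1$ fixes $\Psi_N$. It multiplies $X\Psi_N$ and $X^*\Psi_N$ by the two phases $e^{\pm2\pi iN/V}\neq1$, so both vectors are orthogonal to $\Psi_N$. The mean of their energies exceeds $E(N)$ by
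\[
\sum_{z\sim z'}\Big(1-\cos\frac{2\pi(z-z')}V\Big)\la a_z^*a_{z'}\ra\leq\frac{2\pi^2\ell^{2d-2}}{V^2}\,2dN .
\]
Since $V=\ell^{2d}$, this is the stated bound.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\geq1$ and $0<U\leq\infty$. If an admissible density $\rho$ is not an integer, then $I(\rho)$ consists of a single point $\mu(\rho)$. Equivalently, there is no plateau at $\rho$, and the energy density $e$ is differentiable there.
\end{theorem}

\begin{proof}
Suppose that $\mu$ is an interior point of $I(\rho)$, and let $\Psi_N$ be a $\mu$-ground state in $\Lambda_\ell$. By Proposition \ref{limit}, $N/V\to\rho$ as $\ell\to\infty$, so $N/V$ is not an integer for large $\ell$. Lemma \ref{twist} gives $E^*(N)-E(N)\to0$. This contradicts Theorem \ref{gapped}.
\end{proof}

\subsection{Case of a non-integer density.}

It remains to pass from the thermodynamic statement to canonical ground states in arbitrary boxes. As in \cite{PZ}, monotonicity in $N$ lets us enclose the canonical system between two grand-canonical ones.

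\begin{theorem}\label{critical}
Let $\rho$ be admissible and not an integer. Let $\Lambda\to\infty$ through boxes of any shape, with $N/V\to\rho$.
\begin{enumerate}
\item We have $E(N)/V\to e(\rho)$, and both $E(N+1)-E(N)$ and $E(N)-E(N-1)$ tend to $\mu(\rho)$. In particular $\Delta(N)\to0$.
\item With $\mu=\mu(\rho)$ in the definition of $G$, we have for every $R$
\begin{equation}\label{lower}
\liminf_{\Lambda\to\infty}\int_{-R}^R\sum_{|x|\leq R}G(x,\tau)\,d\tau\geq\frac R{1+4d}.
\end{equation}
In particular, no bound $G(\xi)\leq C(1+\|\xi\|)^{-d-\varepsilon}$ with $\varepsilon>0$ can hold uniformly in $\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu_1<\mu(\rho)<\mu_2$. By Theorem \ref{main}, $\rho_+(\mu_1)<\rho<\rho_-(\mu_2)$. Let $N_1$ and $N_2$ be the particle numbers of a $\mu_1$-ground state and of a $\mu_2$-ground state. By Proposition \ref{limit}, $N_1<N<N_2$ in wide boxes. The increments of $E$ are non-decreasing by Theorem \ref{convex}. Hence
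\begin{eqnarray*}
\mu_1&\leq&E(N_1+1)-E(N_1)\ \leq\ E(N)-E(N-1)\\
&\leq&E(N+1)-E(N)\ \leq\ E(N_2)-E(N_2-1)\ \leq\ \mu_2 .
\end{eqnarray*}
Since $\mu_1$ and $\mu_2$ are arbitrary, both increments converge to $\mu(\rho)$.

By convexity, $\Psi_N$ is a $\mu_\Lambda$-ground state for $\mu_\Lambda=E(N)-E(N-1)$. The concave functions $g_\Lambda$ converge locally uniformly, so
\[
E(N)/V=g_\Lambda(\mu_\Lambda)+\mu_\Lambda N/V\to g(\mu(\rho))+\mu(\rho)\rho=e(\rho).
\]
This proves the first part. It also shows that $\omega_+\to0$ for $\mu=\mu(\rho)$, and (\ref{lower}) follows from (\ref{key}). A uniform bound of the stated form would make the left side of (\ref{lower}) $o(R)$ as $R\to\infty$.
\end{proof}

\section{Conclusion}

(a) For the perfect gas, log-concavity in the particle number is what connects the two ensembles in \cite{PZ}. At zero temperature it persists under any on-site repulsion, so that every canonical ground state is also a grand-canonical one. The same positivity shows that the gap at fixed $N$ is at least the charge gap. This is the property that an insulating density wave lacks, and it is what allows the Lieb--Schultz--Mattis argument to exclude fractional plateaus.

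The Casimir boxes serve as a tool. The twist costs an energy of order $V^{1-2\alpha_1}$, so it is effective beyond the same threshold $\alpha_1=1/2$ that marks type III condensation of the perfect gas in \cite{BL,PZ}. The conclusion holds for all shapes, because the function $g$ does not depend on the shape.

(b) We have established the part of the phase diagram of \cite{FWGF} which says that the only insulating plateaus are the integer ones. We have not proved that the gas is condensed or superfluid at non-integer density, and (\ref{lower}) is much weaker than long-range order. Nor have we excluded jumps of the density as a function of $\mu$, or bounded the compressibility from below. Theorems \ref{convex} and \ref{wick} hold on arbitrary connected graphs with arbitrary external potentials, and may be of use for these questions and for disordered systems.

\end{document}
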